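\documentclass[12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\a{\mathfrak{a}}
\def\g{\mathfrak{g}}
\def\cc{\mathfrak{c}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\B{\mathcal{B}}
\def\I{\mathcal{I}}
\def\M{\mathcal{M}}
\def\OO{\mathcal{O}}
\def\DD{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\begin{frontmatter}

\title{A positive product formula for the generalized spherical functions of type $A$ at the multiplicities of the exceptional series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
R\"osler and Voit conjectured that the Heckman--Opdam hypergeometric functions satisfy a product formula with probability measures, whether or not they come from a symmetric space. We prove this for the root systems of type $A$, in every rank, at the five non-geometric multiplicities $m=1/3$, $1/2$, $2/3$, $4/3$ and $3/2$. The kernel is explicit. It is an integral, over hyperbolic plane curves, of the Siegel theta series of the root lattice $E_8$, $E_7$, $E_6$, $A_2$ or $A_1$ respectively. The lattice $D_4$ gives the kernel of the real symmetric space. We deduce the positive product formula in the Dunkl setting, that is, the positivity of $\beta$-addition for these values of $\beta=m$.
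\end{abstract}

\begin{keyword}
generalized spherical function, product formula, Dunkl, hyperbolic curve, theta series, exceptional series
\end{keyword}
\end{frontmatter}

\section{Introduction}

We first fix the setting, in the notation of \cite{Sawyer}; the general theory is in \cite{HS,Opdam}. Let $\a$ be the space of real diagonal $n\times n$ matrices, $\a^+$ the chamber $x_1>\dots>x_n$ and $W=S_n$. Put $d(X)=\prod_{i<j}\sinh(x_i-x_j)$. For a multiplicity $m=2k>0$, the generalized spherical functions $\phi_\lambda=\phi^{(m)}_\lambda$ are the $W$-invariant analytic joint eigenfunctions, equal to $1$ at the origin, of the commutative algebra of Heckman--Opdam operators. This algebra contains
\[
L=\sum_i\frac{\partial^2}{\partial x_i^2}+m\sum_{i<j}\coth(x_i-x_j)\Big(\frac{\partial}{\partial x_i}-\frac{\partial}{\partial x_j}\Big).
\]
For $m=1$, $2$, $4$ (and $m=8$ if $n=3$) they are the spherical functions of a symmetric space.

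In these geometric cases, integration over a compact group gives two positivity properties. The first is the Laplace-type representation of $\phi_\lambda$. Sawyer \cite{Sawyer} proved that it holds for every $m>0$ and found its support. This is now known for all root systems \cite{MS,Langen}. The second is the product formula
\begin{align}
\phi_\lambda(e^X)\,\phi_\lambda(e^Y)=\int_{\overline{\a^+}}\phi_\lambda(e^H)\,d\mu_{X,Y}(H),\label{PF}
\end{align}
in which $\mu_{X,Y}$ is a compactly supported probability measure that does not depend on $\lambda$. R\"osler and Voit \cite{RV} conjectured that (\ref{PF}) also holds for all multiplicities; see also \cite{RV2}. In random matrix theory, this is the question whether the $\beta$-product and the $\beta$-sum of two spectra are probability distributions \cite{GM}.

The conjecture is true in rank one \cite{FK} and for some families of type $BC$ that interpolate between groups \cite{Roesler,Voit}. In type $A$, we know of no published proof in all ranks for any $m>0$ other than $1$, $2$ and $4$. We give one for five new values. They are indexed by root lattices $\Lambda$ of rank $r$, through the relation $m=(10-r)/6$:
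\begin{align}
\begin{array}{c|cccccc}
\Lambda&E_8&E_7&E_6&D_4&A_2&A_1\\\hline
m&1/3&1/2&2/3&1&4/3&3/2
\end{array}\label{table}
\end{align}
These are the simply laced members of the exceptional series of \cite{MMS,Deligne}. We do not settle the conjecture for general $m$.

No compact group is available for the new values. We integrate instead over the hyperbolic plane curves of degree $n$ that meet the three sides of a triangle at points prescribed by $X$, $Y$ and $H$. The link between these curves and Horn's problem is due to Speyer \cite{Speyer}. Our task is to find the right density on them.

From now on, $\Lambda$ and $m=2k$ are as in (\ref{table}), so that $r+2=12(1-k)$. We assume $n\geq3$, the case $n=2$ being classical, and we put
\[
g=(n-1)(n-2)/2,\qquad \varkappa=1+k(n-1).
\]

In Section \ref{density}, we define the density $Z$ and show that it is positive. In Section \ref{divergence}, we prove a first order differential identity for $Z$; this is where the list (\ref{table}) comes from. In Section \ref{singular}, we show that $Z$ is locally integrable and that the singular curves contribute no boundary term to the identity.

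In Section \ref{product}, we obtain (\ref{PF}) with its kernel (Theorem \ref{main}). In Section \ref{Dunkl}, we pass to the Dunkl setting.

\section{The theta density of a hyperbolic curve}\label{density}

Let $V$ be the space of real forms of degree $n$ in $w=(w_1,w_2,w_3)$. Its dimension is $g+3n$. We write $\Delta$ for the discriminant and $C_p$ for the complex curve $p=0$.

A form $p$ is \emph{hyperbolic} with respect to $o\in\R^3$ if $p(o)\neq0$ and the real lines through $o$ meet $C_p$ in real points only. It is then hyperbolic with respect to every point of its \emph{cone}, the component of $\{p\ne0\}$ that contains $o$. Affine coordinates $(s,t)$ are \emph{adapted} to $o$ if they come from unimodular linear coordinates $(t,s,1)$ in which $o=(1,0,0)$. For real $s$, all the roots $t$ are then real. By Rellich's theorem, every branch of $C_p$ at a real point is the graph of a real analytic function of $s$.

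Suppose that $C=C_p$ is smooth and hyperbolic. It has genus $g$, and complex conjugation $\sigma$ exchanges the halves $C^\pm=\{\pm\Im s>0\}$. Let
\[
\mathcal A=\{\gamma-\sigma\gamma\colon \gamma\in H_1(C^+,\partial C^+;{\bf Z})\}\subset H_1(C,{\bf Z}).
\]
Collapsing $C^-$ shows that $\mathcal A$ is a direct summand of rank $g$. It is isotropic because $\sigma$ reverses the orientation. It is therefore the whole lattice of anti-invariant classes.

\begin{definition}
Choose a symplectic basis $(A_a,B_a)$ whose $A$-cycles span $\mathcal A$. Let $v_a$ be the normalized holomorphic forms and $\tau$ the period matrix. Put
\begin{align*}
\Theta&=\sum_{\nu\in\Lambda^g}\exp\Big(\pi i\sum_{a,b}\tau_{ab}(\nu_a,\nu_b)\Big),\qquad
\Omega=\det\Big(\oint_{A_a}s^it^j\,\frac{ds}{p_t}\Big)_{i+j\leq n-3},\\
Z&=|\Delta|^{k-1}\,|\Omega|^{-r/2}\,\Theta .
\end{align*}
\end{definition}

Since $\Lambda$ is even, $Z$ does not depend on the choice of such a basis. It is invariant under ${\bf SL}(3,\R)$. The degrees of $\Delta$ and $\Omega$ are $3(n-1)^2$ and $-g$, so $Z$ is homogeneous and
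\begin{align}
\deg Z+\dim V=3\varkappa.\label{degree}
\end{align}
For example, if $n=3$ and $m=1/3$, then $Z$ is a multiple of $|\Delta|^{-5/6}$ times the Aronhold invariant of degree four.

The terms of $\Theta$ have both signs when $C^+$ has positive genus, so the next statement needs a proof.

\begin{lemma}\label{positive}
We have $Z>0$ on smooth hyperbolic curves.
\end{lemma}

\begin{proof}
For $\nu\in(\Lambda\otimes\R)^g$, let $\varphi_\nu=\sum\nu_av_a$. Comparing $A$-periods gives $\sigma^*\Re\varphi_\nu=-\Re\varphi_\nu$, so $\Re\varphi_\nu$ vanishes along the real locus. Hence the form $\alpha_\nu$, equal to $2\Re\varphi_\nu$ on $C^+$ and to $0$ on $C^-$, is closed. Its $A$-periods are $\nu$, and its $B$-periods are $\mathsf N\nu$ for an integer matrix $\mathsf N$. Put $\mathsf N(\nu,\nu')=\sum\mathsf N_{ab}(\nu_a,\nu'_b)$ and
\[
Q(\nu,\nu')=\int(\alpha_\nu\wedge*\alpha_{\nu'}),\qquad
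\varpi(\nu,\nu')=\int(\alpha_\nu\wedge\alpha_{\nu'})=\mathsf N(\nu,\nu')-\mathsf N(\nu',\nu).
\]
The bilinear relations, applied to $\int(\alpha_\nu\wedge\Re\varphi_\nu)=0$ and to $\int(\varphi_\nu\wedge\bar\varphi_\nu)$, give $\tau(\nu,\nu)=\mathsf N(\nu,\nu)+\frac i2Q(\nu,\nu)$.

By Cauchy--Schwarz, $\varpi(\nu,\nu')^2\leq Q(\nu,\nu)\,Q(\nu',\nu')$. Equality with $\nu,\nu'\neq0$ would make $*\alpha_\nu$ proportional to $\alpha_{\nu'}$. Then $\varphi_\nu$ would vanish along the real locus, which is impossible. Thus $(1-\epsilon)Q+i\varpi$ is a positive Hermitian form for some $\epsilon>0$.

Let $\Psi(\nu)=(-1)^{\mathsf N(\nu,\nu)}e^{-\pi(1-\epsilon)Q(\nu,\nu)/2}$ on $\Lambda^g$. Then
\[
\Psi(\nu-\nu')=\Psi(\nu)\,\Psi(\nu')\,\exp\big(\pi((1-\epsilon)Q+i\varpi)(\nu,\nu')\big).
\]
By Schur's product theorem, $\Psi$ is positive definite. Its Fourier series is therefore nonnegative, with mean $1$. The Fourier series of $e^{-\pi\epsilon Q(\nu,\nu)/2}$ is strictly positive by Poisson summation. Finally, $\Theta$ is the value at $0$ of the convolution of these two functions.
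\end{proof}

\section{A divergence formula}\label{divergence}

We need the correlation functions that accompany $\Theta$. Let $\g$ be the simple Lie algebra with root lattice $\Lambda$, the roots having norm $2$. Let $h^\vee$ be its Coxeter number. Let $\mathbb V$ be the vertex algebra of $\Lambda$, which is the level one vacuum module of $\hat\g$ \cite{FrK}. It has currents $J(z)$, $J\in\g$, and stress tensor $T(z)=\sum L_jz^{-j-2}$.

On a compact Riemann surface with a symplectic basis, let $E(P,Q)$ be the prime form and $B(P,Q)$ the bidifferential with zero $A$-periods. In a local coordinate, write $B=((z-z')^{-2}+R(z)+o(1))\,dz\,dz'$. To a finite collection $u$ of vectors of $\mathbb V$, inserted at distinct points with local coordinates, one attaches a number $\langle u\rangle$. For vertex operators with $\sum\alpha_i=0$, it is
\[
\pm\prod_{i<j}E(P_i,P_j)^{(\alpha_i,\alpha_j)}\sum_{\nu\in\Lambda^g}\exp\Big(\pi i\,\tau(\nu,\nu)+2\pi i\sum_{a,i}(\nu_a,\alpha_i)\int^{P_i}v_a\Big),
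\]
with the usual cocycle sign, and it vanishes if $\sum\alpha_i\neq0$. We use the following standard properties \cite{DVV,TUY}. They express the transformation laws, Rauch's variational formulae and the degeneration formulae for $\tau$, $v_a$ and $E$ \cite{Fay1,Fay2}.

\begin{itemize}
\item[(C1)] The number $\langle u\rangle$ depends on the basis only through the span of the $A$-cycles, and $\langle1\rangle=\Theta$. The operator product expansions of $\mathbb V$ hold. In particular, $\langle J(\cdot)u\rangle$ is a meromorphic $1$-form with poles only at the insertions, where its Laurent coefficients are given by the action of $\hat\g$ on $u$. Also $\langle J(\cdot)\rangle=0$.

\item[(C2)] Let the surface cover the $s$-sphere, with simple branch points $P_j$ at which $s=s_j+z^2/2$. Keep the insertions and their coordinates fixed over the sphere. Then
\[
\partial_{s_j}\langle u\rangle=\langle T(P_j)u\rangle-\tfrac r2R_j\langle u\rangle,\qquad R_j=R(P_j),
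\]
where $T$ and $R$ are taken in the coordinate $z$.

\item[(C3)] Let $\Omega$ be the determinant of the $A$-periods of a given basis of holomorphic forms. A change of symplectic basis turns $\Omega^{-r/2}\langle u\rangle$ into a constant linear combination of the analogous sums over the cosets of $\Lambda^g$ in $(\Lambda^*)^g$. The resulting linear transformations form a finite group and do not depend on $u$.

\item[(C4)] Let the surface degenerate to a nodal curve, away from the insertions, with vanishing cycles in the span of the $A$-cycles. Then $\langle u\rangle$ is holomorphic in the plumbing parameters, and its limit is the product of the correlation functions of the normalized components. At a single non-separating node with parameter $q$, a coset sum is $q^h$ times a holomorphic function, where $2h$ is the minimal norm of the coset attached to the vanishing cycle.
\end{itemize}

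For the lattices (\ref{table}), every nonzero class of $\Lambda^*/\Lambda$ has minimal norm $2(1-k)$. So $h$ is $0$ or $1-k$ in (C4). The essential property of these lattices is the following one.

\begin{lemma}\label{null}
Let $(J_b)$, $(J^b)$ be dual bases of $\g$. For $J\in\g$, put $N_J=L_{-2}J-\frac12J''$ and $U_J(z,z')=\frac1{2h^\vee}\sum_b[J,J_b](z)\,J^b(z')$. Then $U_J$ is antisymmetric and
\[
U_J(z,-z)=\frac{J(0)}{2z}+z\Big(\frac{J''(0)}{12}+\frac{N_J(0)}{3(1-k)}\Big)+O(z^3).
\]
\end{lemma}

\begin{proof}
By equivariance, we may take $J$ in the Cartan subalgebra. Summing over the $rh^\vee$ roots, we have
\[
U_J(z,z')=\frac1{2h^\vee(z-z')^2}\sum_\alpha(\alpha,J)\,{:}\exp\int_{z'}^z\alpha(\zeta)\,d\zeta{:}\,,
\]
and only the odd terms of the exponential survive. The only quartic invariant of ${\rm Aut}\,\Lambda$ is $|x|^4$, up to a scalar; for $D_4$, this group is $W(F_4)$. Averaging over the unit sphere fixes the constants in
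\[
\sum_\alpha(\alpha,x)^2=2h^\vee|x|^2,\qquad\sum_\alpha(\alpha,x)^4=\frac{12h^\vee}{r+2}|x|^4 .
\]
Now $\int_{-z}^z\alpha=2z\,\alpha(0)+\frac{z^3}3\alpha''(0)+\cdots$. The linear term of the exponential gives $J/(2z)+zJ''/12$. The cubic term gives $\frac{4z}{r+2}{:}JT{:}$, normally ordered in the Heisenberg modes. We have ${:}JT{:}=N_J$ and $r+2=12(1-k)$.
\end{proof}

For later use, we work on families that are larger than $V$. Fix a reduced form $p_0$, hyperbolic with respect to $o$, with $p_0(o)=1$. Choose adapted coordinates whose line at infinity is transversal to the curve. Choose $\varrho$ so that the roots $t_i(s)$ are distinct for $|s|\geq\varrho/2$.

Consider the polynomials $f(s,t)$ near $p_0$ that are monic of degree $n$ in $t$, with coefficients bounded and holomorphic on $|s|<2\varrho$. Gluing $n$ discs $\{|s|>\varrho/2\}\cup\{\infty\}$ to $\{f=0\}$ gives a compact curve $C_f$ over the $s$-sphere. Let $D$ be its fibre over $\infty$ and $\omega$ its dualizing sheaf.

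\begin{definition}
For $d\geq1$, let $\B_d$ be the set of those $f$ for which $t$ extends to $C_f$ with poles only on $D$, of order at most $d$.
\end{definition}

We identify a variation $\delta f$ with the form $\delta t\,ds=-\delta f\,ds/f_t$. Since $H^1(C_f,\omega((d+2)D))=0$, the implicit function theorem shows that $\B_d$ is a complex manifold with tangent space $H^0(C_f,\omega((d+2)D))$. The family $\B_1$ consists of the monic plane curves near $p_0$. For large $d$, the family $\B_d$ is a versal deformation of all the singular points simultaneously.

We extend $\Delta$ to a reduced real equation of the singular locus in $\B_d$. We extend $\Omega$ by using a real holomorphic frame of $H^0(C_f,\omega)$. A general singular curve has one node. This node is non-separating, since components of degrees $n_1$, $n_2$ over the sphere, with $n_1+n_2=n$, have intersection number $n_1n_2\geq2$.

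Off $\Delta=0$, the $A$-periods of $t\,ds$ and the coefficients of its principal parts on $D$, with one residue omitted, are local coordinates $I_\beta$. Their volume form $dI$ is $\Omega$ times a holomorphic volume form of $\B_d$. On $\B_1$, it is $\Omega\,dp$ times a function of the part of $p$ of top degree.

At a simple branch point $P_j$, we write $t=t_0+t_1z+t_2z^2+t_3z^3+\cdots$. The next lemma amounts to a formula for the Bergman tau function of \cite{KK}.

\begin{lemma}\label{tau}
The form
\[
\vartheta=d\log(\Delta\,\Omega^6)+\sum_j\big(6R_j\,ds_j-\tfrac12\,d\log t_1(P_j)\big)
\]
does not depend on the symplectic basis and is holomorphic on $\B_d$. It vanishes on the families of plane curves with fixed part of top degree.
\end{lemma}

\begin{proof}
A change of basis multiplies $\Omega$ by $\det(\mathsf C\tau+\mathsf D)$ and adds $-2\pi i\,v^T(\mathsf C\tau+\mathsf D)^{-1}\mathsf Cv$ to $B$. Since $\partial_{s_j}\tau=2\pi i\,v(P_j)v(P_j)^T$, the form $d\log\Omega+\sum R_j\,ds_j$ is unchanged.

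Near a smooth point where $f_t=0$, write the curve as $s=S(t)$. Then $t_1^2=1/S''$, $\delta s_j=\delta S$ and $R_j=t_1^2R(t)+\frac16\{t,z\}$, where $\{t,z\}$ is the Schwarzian. Expanding $S$ to order four gives
\[
6R_j\,\delta s_j-\tfrac12\delta\log t_1=\Res_{P_j}\Big(\frac{6R(t)\,\delta S}{S'}+\frac{\delta S''}{4S'}-\frac{S'''\,\delta S}{4S'^2}\Big)dt .
\]
The sum of these residues is a contour integral. So $\vartheta$ remains holomorphic when branch points collide on a smooth curve.

Near a general node, take the vanishing cycle as an $A$-cycle, so that $\Omega$ is a unit. There are two branch points $s_\pm=s_0\pm\sqrt q$. Up to units, $\Delta=q$ and $t_1(P_+)t_1(P_-)=\sqrt q$. Put $\zeta=s-s_0+\sqrt{(s-s_0)^2-q}$. The form $B-d\zeta\,d\zeta'/(\zeta-\zeta')^2$ is holomorphic on the neck, has no periods there and is bounded on its boundary. It therefore contributes $O(|q|^{1/2})$ to $R_\pm$, and
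\[
R_\pm=\mp\frac1{4(s_+-s_-)}+O(|q|^{1/2}).
\]
Thus $\vartheta=(1-\frac34-\frac14)\,dq/q+O(1)$ is bounded. By the theorems of Riemann and Hartogs, $\vartheta$ is holomorphic on $\B_d$.

The same argument applies on the whole affine space of plane curves with a given part of top degree. There $\vartheta$ is invariant under the dilations of the $(s,t)$-plane, which contract this space to a point. Hence $\vartheta=0$.
\end{proof}

We come to the main computation. Let $u$ be inserted over fixed points with $|s|>\varrho$, and let $\eta=\langle J(\cdot)u\rangle$. Summing over the ordered pairs of distinct points of the fibre over $s$, put
\[
F_1(s)=\sum_{P\neq P'}\frac{\eta(P)/ds}{t(P)-t(P')},\qquad
F_2(s)=\sum_{P\ne P'}\frac{\langle U_J(P,P')u\rangle/ds^2}{t(P)-t(P')}.
\]

\begin{proposition}\label{key}
Let $\chi(s)$ be a polynomial such that $\chi\eta$ has poles only on $D$, of order at most $d+2$. Let $\Phi$ be the corresponding vector field on $\B_d\setminus\{\Delta=0\}$, and put $\mathcal N=(\Delta\,\Omega^6)^{k-1}$. Then, with the divergence taken with respect to $dI$,
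\[
\mathcal N^{-1}\dv_I(\mathcal N\Phi)=(k-1)\,\vartheta(\Phi)+\frac1{2\pi i}\oint_{|s|=\varrho}\big(6(1-k)\chi F_2-k\chi'F_1\big)\,ds .
\]
\end{proposition}

Note that $\mathcal N\,\Omega=\Delta^{k-1}\Omega^{-r/2}$ is the factor in the definition of $Z$.

\begin{proof}
We may assume that the branch points are simple and the $s_j$ distinct. At $P_j$, write $\eta=(\eta_0+\eta_1z+\eta_2z^2+\cdots)\,dz$, $\chi=\chi_j+\chi_j'z^2/2+\cdots$ and $n_j=\langle N_J(P_j)u\rangle$. Comparing coefficients in $\delta t\,ds=\chi\eta$ gives
\begin{align}
\Phi s_j=-\frac{\chi_j\eta_0}{t_1},\qquad
\Phi\log t_1=\frac1{t_1}\Big(\chi_j\eta_2+\frac{\chi_j'\eta_0}2-\frac{3\chi_j\eta_0t_3}{t_1}\Big).\label{speed}
\end{align}

By (C2) and the expansion of $T(0)J(z)$, the form $\zeta_j=\chi\,\partial_{s_j}\eta$ has its only pole off $D$ at $P_j$, where
\[
\frac{\zeta_j}{dz}=\frac{\chi_j\eta_0}{z^2}+\chi_jn_j+\frac{\chi_j'\eta_0}2-\frac r2R_j\chi_j\eta_0+O(z).
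\]
Let $v_\beta$ be the form that corresponds to $\partial/\partial I_\beta$. Then $\partial s_j/\partial I_\beta=-v_\beta(P_j)/t_1$, and so
\[
\dv_I\Phi=-\sum_j\frac1{t_1}\sum_\beta v_\beta(P_j)\,I_\beta(\zeta_j).
\]
The form $\sum_\beta I_\beta(\zeta_j)v_\beta$ has the same $A$-periods and the same principal parts on $D$ as $\zeta_j$, and it has no other pole. Hence it equals $\zeta_j-\chi_j\eta_0B(P_j,\cdot)$. Since $r/2+1=6(1-k)$, we get
\[
\dv_I\Phi=-\sum_j\frac1{t_1}\Big(\chi_jn_j+\frac{\chi_j'\eta_0}2-6(1-k)R_j\chi_j\eta_0\Big).
\]
We compute $\Phi\log\mathcal N$ from (\ref{speed}) and the definition of $\vartheta$. The terms in $R_j$ cancel. With $\Xi_j=n_j+\frac{1-k}2(\eta_2-3\eta_0t_3/t_1)$, we are left with
\begin{align}
\mathcal N^{-1}\dv_I(\mathcal N\Phi)=(k-1)\vartheta(\Phi)-\sum_j\frac1{t_1}\Big(\chi_j\Xi_j+\frac{3-k}4\chi_j'\eta_0\Big).\label{sum}
\end{align}

The curve is embedded over the disc, so $F_1$ and $F_2$ have no poles there other than the $s_j$. At $s_j$, only the two pairs $(z,-z)$ and $(-z,z)$ contribute to the pole. Indeed, the other terms have at most simple poles in $z$, and their sum is even. By Lemma \ref{null},
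\[
F_1=\frac{\eta_0}{t_1z^2}+O(1),\qquad
F_2=-\frac{\eta_0}{2t_1z^4}-\frac{\Xi_j}{3(1-k)t_1z^2}+O(1).
\]
As $z^2=2(s-s_j)$, the residue of $6(1-k)\chi F_2-k\chi'F_1$ at $s_j$ is
\[
-\frac1{t_1}\Big(\chi_j\Xi_j+\frac{3(1-k)}4\chi_j'\eta_0+\frac k2\chi_j'\eta_0\Big).
\]
This is the $j$-th term of (\ref{sum}).
\end{proof}

We now return to $V$. Fix a unit vector $h\in\Lambda\otimes\R\subset\g$, and let $\omega_p=ds/p_t$ be the Poincar\'e residue. For $p$ smooth and hyperbolic and $o\in\R^3$, the expression
\[
M_o(P,Q)=\frac{\det(o,P,Q)^2\,\langle h(P)h(Q)\rangle}{\Theta\,\omega_p(P)\,\omega_p(Q)}
\]
is a holomorphic section of $\OO(n-1)\boxtimes\OO(n-1)$ on $C_p\times C_p$. It extends uniquely to a symmetric form $M_o(w,w')$ of bidegree $(n-1,n-1)$, which is quadratic in $o$. If $\ell$ is a linear form and $w$ is fixed, then $\ell\,M_o(\cdot,w)$ is a vector field on an open subset of $V$.

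\begin{theorem}\label{identity}
Let $p$ be smooth and hyperbolic with respect to $o$. In adapted coordinates, with $t_i$ the roots of $p(s,\cdot)$,
\begin{align}
M_o\big((s,t),(s,t')\big)=\sum_i\frac{p(s,t)\,p(s,t')}{(t-t_i)(t'-t_i)},\qquad M_o(o,w)=p(o)\,\partial_op(w).\label{bez}
\end{align}
Moreover, for all $\ell$ and $w$,
\begin{align}
\dv\big(Z\,\ell\,M_o(\cdot,w)\big)=Z\big(2\varkappa\,\ell(o)\,\partial_op(w)-k\,\ell(w)\,\partial_o^2p(w)\big).\label{div}
\end{align}
\end{theorem}

\begin{proof}
Both sides of the first formula in (\ref{bez}) have degree less than $n$ in $t$ and in $t'$, and both equal $\delta_{ij}\,p_t^2$ at $(t_i,t_j)$. The coefficient of $t^{n-1}$ gives the second formula.

For (\ref{div}), suppose first that $\ell(o)=0$. We may assume that $\ell$ is the line at infinity, that it is transversal to $C_p$ and that $p(o)=1$. Fix a real $s_*>\varrho$, and let $Q_i=(s_*,t_i)$ be the points over it. The vector field $\Phi_i=-\ell\,M_o(\cdot,Q_i)/p_t(Q_i)$ corresponds to the form $(s-s_*)^2\langle h(\cdot)h(Q_i)\rangle/\Theta$. It fixes the part of top degree, and $\Phi_it_j=\delta_{ij}$.

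Apply Proposition \ref{key} with $\chi=(s-s_*)^2$. The term in $\vartheta$ vanishes by Lemma \ref{tau}. The integrand is $O(s^{-2})$ at infinity and $\chi F_2$ is regular at $s_*$. So only the pole of $\chi'F_1$ at $s_*$ contributes, and
\[
\dv(Z\Phi_i)=2kZ\sum_{j\neq i}\frac1{t_i-t_j}.
\]
For $w=(s_*,t)$, Lagrange interpolation gives $\ell M_o(\cdot,w)=-\sum_i\prod_{j\ne i}(t-t_j)\,\Phi_i$. The coefficient of $\Phi_i$ is killed by $\Phi_i$. The divergence in (\ref{div}) is therefore
\[
-2kZ\sum_{i\neq j}\frac{p(w)}{(t-t_i)(t_i-t_j)}=-kZ\,p_{tt}(w).
\]
This extends to all $w$, since both sides are polynomials.

In general, $\dv(Z\ell M_o(\cdot,w))+kZ\ell(w)\partial_o^2p(w)$ is linear in $\ell$ and quadratic in $o$. By the first case, it has the form $\ell(o)\,G(o)$ with $G$ linear. Apply the operator $\sum_i\partial^2/\partial\ell_i\,\partial o_i$, which sends $\ell(o)G(o)$ to $4G(o)$.

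This operator sends $\ell(w')M_o(w',w)$ to the derivative of $M_o(w',w)$, with respect to $o$, in the direction $w'$. The derivative vanishes for $w'\in C_p$, so it is a multiple of $p(w')$. Taking $w'=o$ shows that it is $2p(w')\,\partial_op(w)$. By (\ref{degree}),
\[
4G=\big(2(3\varkappa+1)+2k(n-1)\big)Z\,\partial_op(w)=8\varkappa Z\,\partial_op(w).\qedhere
\]
\end{proof}

\section{Extension to the singular curves}\label{singular}

The density $Z$ is unbounded, and hyperbolic curves can have complicated singularities, both real and non-real. We do not estimate $Z$ near each of them. We show instead that the correlation functions satisfy a differential system which is non-characteristic in enough directions.

Let $\B=\B_d$, with $d$ so large that the family is versal. Let $\B^+$ be the set of real $f\in\B$ such that $C_f$ is smooth and all the roots are real for real $s$. It is a union of components of the real points of $\{\Delta\ne0\}$. The lattice $\mathcal A$ is defined on $\B^+$ as before, and we use it to define
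\[
[u]=|\Delta|^{k-1}|\Omega|^{-r/2}\langle u\rangle\quad\hbox{on }\B^+ .
\]

Fix $f_0$ in the closure of $\B^+$. Let $\OO$ and $\DD$ be the rings of germs at $f_0$ of holomorphic functions and of differential operators. Let $\I$ be the $\OO$-module generated by the germs of the $[u]$, where $u\in\mathbb V^{\otimes n}$ is inserted on $D$ with the coordinate $1/s$.

By (C3), the $[u]$ continue from each local component of $\B^+$ to one finite cover of $\{\Delta\neq0\}$. By (C3) and (C4), the functions $\Delta\cdot[u]$ are bounded near the general singular curves. They are therefore holomorphic on the normalization of $\B$ in that cover. This has three consequences.
\begin{itemize}
\item The module $\I$ is finitely generated.
\item The $\DD$-module $\M=\DD\I$ is regular holonomic.
\item By Cartan's theorem on the closedness of submodules, $\I$ contains the $[u]$ with further insertions over $|s|\geq\varrho$, and their contour integrals against holomorphic functions.
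\end{itemize}

The \emph{class} of a variation is the image of $\delta f$ modulo $(f,f_s,f_t)$. By versality, every class is that of a vector field on $\B$. The form $[J(\cdot)u]$ lies in $H^0(C_f,\omega(jD))$ for some $j$. Its coordinates in a holomorphic frame of this bundle are determined by finitely many Laurent coefficients on $D$, so they belong to $\I$. Thus this form has a class, with coefficients in $\I$.

\begin{lemma}\label{relations}
\begin{enumerate}
\item If $\theta$ is a holomorphic vector field of class zero, then $\theta\I\subset\I$.
\item If $\Phi$ is a vector field on $\B$ with coefficients in $\I$ and with the same class as $[J(\cdot)u]$, then $\dv\Phi\in\I$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Write $\theta f\equiv\alpha f_s$ modulo $(f,f_t)$. Then $\theta s_j=-\alpha(P_j)$. By (C2) and the residue theorem,
\[
\theta\langle u\rangle=-\frac1{2\pi i}\oint\alpha\,\big(\langle T(\cdot)u\rangle-\tfrac r2R\,\langle u\rangle\big)\,ds,
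\]
where the integral is over the $n$ circles $|s|=\varrho$. The function $\theta\log\Omega-\frac1{2\pi i}\oint\alpha R\,ds$ does not depend on the symplectic basis, as in Lemma \ref{tau}. It is bounded near a general node, hence holomorphic. So is $\theta\log\Delta$, because $\theta$ is tangent to $\{\Delta=0\}$. Therefore $\theta[u]\in\I$.

2. For large $d'$, the form $[J(\cdot)u]$ is a vector field on $\B_{d'}\supset\B$. By Proposition \ref{key} with $\chi=1$ and Lemma \ref{tau}, its divergence lies in the module $\I$ of $\B_{d'}$. Extend coordinates of $\B$ to $\B_{d'}$. By versality, we can complete the corresponding coordinate fields to a frame by adding fields of class zero. By part 1, the components along the added fields contribute elements of $\I$ to the divergence. We drop them and restrict to $\B$. This proves the claim for one $\Phi$, and part 1 gives it for the others.
\end{proof}

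Let $\M'$ be the $\DD$-module generated by the $\OO$-module $\I$, subject only to the relations of Lemma \ref{relations}. It has $\M$ as a quotient. Let $\cc_f\subset T_f\B$ be the space of variations $\delta f$ that lie in the conductor ideal of $C_f$. These correspond to the forms that are holomorphic on the normalization, away from $D$.

\begin{lemma}\label{char}
Every characteristic covector of $\M'$ at $f_0$ vanishes on $\cc_{f_0}$.
\end{lemma}

\begin{proof}
Let $\xi$ be characteristic, $C=C_{f_0}$, and let $\mathfrak m$ be the maximal ideal of $\OO$. There is a nonzero linear form $\varepsilon$ on $\I/\mathfrak m\I$ that kills the symbols at $\xi$ of all the relations.

By the first set of relations, $\xi$ depends only on the class of a variation. By local duality, there is a rational function $b$ on $C$, regular off $D$ and the singular points, such that $\xi(\eta)$ is the sum of the residues of $b\eta$ over the singular points.

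Now $\eta=\varepsilon[J(\cdot)u]$ is a section of $\omega$ on $C\setminus D$. By the second set of relations, $\xi(\eta)=0$. The residue theorem then gives $\sum_D\Res(a\eta)=0$, both for $a=b$ and for every regular function $a$ on $C\setminus D$. In other words, for these $a$ the nonzero linear form $u\mapsto\varepsilon[u]$ kills the images of the operators $J\otimes a$ on $\mathbb V^{\otimes n}$. It also kills the images of their commutators
\[
[J\otimes a,J'\otimes a']=[J,J']\otimes aa'+(J,J')\sum_D\Res(a'\,da).
\]
The brackets $[J,J']$ with $(J,J')=0$ span $\g$. So we may take for $a$ any element of the algebra generated by $b$ and the regular functions. It follows that $\sum_D\Res(a'da)=0$ on this algebra.

Suppose that $b$ has a pole at a point $x\notin D$ of the normalization. The algebra contains the product of the conductor with every power of $b$. It therefore contains a function $a'$ whose only pole off $D$ is a simple pole at $x$. It also contains a function $a$ with no pole off $D$ and a simple zero at $x$. Then $\sum_D\Res(a'da)\neq0$, a contradiction. So $b$ is holomorphic on the normalization off $D$, and $\xi$ vanishes on $\cc_{f_0}$.
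\end{proof}

We will use wave front sets \cite{Hormander} through the following observation.

\begin{lemma}\label{push}
Let $x$ be a smooth real function with $dx\neq0$ at a point. Let $v$ be a distribution whose wave front set does not contain $\pm dx$ there. Suppose that, off $\{x=0\}$, $v$ is a nonnegative locally integrable function $v_0$. Then $v_0$ is integrable near the point, and $v=v_0$ there. In particular, $v$ vanishes near the point if it is supported in $\{x=0\}$.
\end{lemma}

\begin{proof}
For a test function $\chi\geq0$ of small support, the direct image $x_*(\chi v)$ is smooth. Off $0$, it is the direct image of $\chi v_0$. Tonelli's theorem gives $\int\chi v_0=\langle v,\chi\rangle$.
\end{proof}

\begin{proposition}\label{extension}
The functions $[u]$, extended by zero off $\B^+$ on $\{\Delta\ne0\}$, extend to distributions on the real points of $\B$ with the following property. Every local linear differential relation with holomorphic coefficients that holds among the $[u]$ on $\B^+$ also holds among the distributions.
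\end{proposition}

By Lemma \ref{char} and microlocal elliptic regularity, the wave front sets of these distributions then annihilate the spaces $\cc_f$.

\begin{proof}
\emph{Nodal curves.} Suppose that $C_{f_0}$ is nodal, and let $q_i$ be the smoothing parameters of the nodes. By (C3) and (C4), applied at general points of the divisors $q_i=0$, we have $[u]=\sum_\gamma q^\gamma u_\gamma$ with $u_\gamma$ holomorphic and $\gamma_i\in\{k-1,0\}$.

At a real node, $\B^+$ lies on one side, say $q_i>0$. The vanishing cycle belongs to $\mathcal A$, so only $\gamma_i=k-1$ occurs. Two conjugate nodes have equal exponents, because $[u]$ is single-valued on $\B^+$. So the only singular factors are $(q_i)_+^{k-1}$ for real $q_i$ and $|q_i|^{2k-2}$ for complex $q_i$. They are locally integrable, and we take the corresponding distributions. Since $k\notin{\bf Z}$, their derivatives are given by the formal rules, through analytic continuation in the exponent. Hence all relations persist.

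\emph{The induction.} For the other curves, we use induction on the total Milnor number. Near $f_0$, the curves with the same total Milnor number form the equisingular stratum $S$, and the other curves have a smaller one. The stratum is smooth and $T_{f_0}S\subset\cc_{f_0}$. The codimension of this inclusion is a sum over the singular points. A node contributes $0$. A cusp, a tacnode or an ordinary triple point contributes $1$. Any other singularity contributes at least $2$. For these facts, see \cite{DH,GLS}.

By induction, we have a distribution solution of $\M$ off $S$. Solutions of a regular holonomic system on a subanalytic open set are tempered \cite{Kashiwara}. So the distributions extend across $S$, and the relations hold up to errors supported on $S$. We will correct the extensions so that the errors vanish near $f_0$.

By Lemma \ref{char}, the corrected extensions have wave front sets that miss a general conormal covector of $S$. Lemma \ref{push} then shows that the extensions made at different points of $S$ agree. So the problem is local.

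\emph{Codimension at least two.} Let $\mathcal F$ be the $\DD$-module of germs of distributions supported on $S$. It suffices to show that $\Ext^1_\DD(\M,\mathcal F)=0$. Choose normal coordinates $x_1,x_2,\dots$ to $S$ with $\partial_1,\partial_2\in\cc_{f_0}$ at $f_0$. Filter $\mathcal F$ by transversal order. Then $\gr\mathcal F$ is the module of polynomials in the conormal variables $\xi_i$, with distributions on $S$ as coefficients.

By Lemma \ref{char} and the Nullstellensatz, the annihilator of $\gr\M$ contains two homogeneous symbols that reduce at $f_0$ to powers of $\xi_1$ and of $\xi_2$. In each degree, their Koszul complex over $\OO_S[\xi]$ is a complex of finite free $\OO_S$-modules. At $f_0$, it is exact except in the last place. It is therefore split, and remains exact after tensoring with the distributions on $S$. Thus the two symbols form a regular sequence on $\gr\mathcal F$, and $\Ext^1_{\gr\DD}(\gr\M,\gr\mathcal F)=0$. A filtered free resolution of $\M$ now gives $\Ext^1_\DD(\M,\mathcal F)=0$.

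\emph{Codimension one.} Apart from nodes, there is exactly one singular point. It must be real, so it is not a cusp. Choose real coordinates $(x,y)$ on $\B$, where $y$ includes the parameters of the nodes, so that in suitable local coordinates at this point the family is
\[
F=t^2-s^4+x_1s^2+x_2s+x_3\quad\hbox{or}\quad F=t^3-s^2t+x_1s^2+x_2s+x_3t+x_4 .
\]
Give $(s,t;x)$ the weights $(1,2;2,3,4)$ or $(1,1;1,2,2,3)$, and give $y$ weight $0$. Then $F$ has weight $e=4$ or $3$, and $dx$ has weight $e+5$.

The Euler field $\mathcal E$ has class zero, so it preserves $\I$. It generates a circle action on the finite cover, so $\I$ has homogeneous generators. Vector fields of class zero have only components of weight $\geq0$, because their $\delta F$ is a multiple of $F$ modulo $(F_s,F_t)$.

Follow a general ray of the dilations in $\B^+$, with parameter $\epsilon\to0$. The curve degenerates to a rescaled elliptic curve attached to the rest at two or three nodes. The plumbing parameters are $O(\epsilon)$. The vanishing cycles are circles reversed by $\sigma$, so they lie in $\mathcal A$. We have $|\Delta|\asymp\epsilon^{12}$. We also have $|\Omega|\asymp\epsilon^{-1}$: the form $ds/F_t$ has weight $-1$, and multiplying the corresponding element of the frame by $\epsilon$ gives a frame for the nodal limit.

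By (C4), $\langle u\rangle=O(1)$. Hence the densities $v\,dx\,dy$, $v\in\I$, have weights at least
\[
12(k-1)+\frac r2+e+5=6k+e-2>0 .
\]
By (C4) and $\langle J(\cdot)\rangle=0$, the form $\langle J(\cdot)u\rangle$ is $O(\epsilon)$ on the elliptic curve. So the corresponding $\delta F$ has weights at least $2$. In part 2 of Lemma \ref{relations}, we can therefore choose $\Phi$ so that $\Phi\,dx\,dy$ has weights at least
\[
(6k+e-2)+(2-e)=6k>0.
\]
It follows that $\M'$ has homogeneous generators and homogeneous relations, all of positive weight as densities.

A density supported on $S\subset\{x=0\}$ is a finite sum of homogeneous densities of weights $\leq0$. So $\mathcal E-c$ is bijective on such densities for $c>0$. We can therefore correct the extension of each generator so that it is homogeneous. The error in each relation is then homogeneous of positive weight and supported on $S$, hence zero. We have obtained a solution of $\M'$. By Lemmas \ref{char} and \ref{push}, the errors in the remaining relations of $\M$ also vanish.
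\end{proof}

\begin{theorem}\label{distribution}
Fix $o$, and let $\mathcal U\subset V$ be the open set of reduced forms with $p(o)>0$. Extend $Z$ by zero outside the smooth forms that are hyperbolic with respect to $o$. Then $Z$ is locally integrable on $\mathcal U$. Moreover, $ZM_o$ extends to a symmetric form with distribution coefficients, supported on the hyperbolic forms, such that (\ref{bez}) multiplied by $Z$, and (\ref{div}), hold on $\mathcal U$.
\end{theorem}

\begin{proof}
By homogeneity, we may work on $\B_1\subset\B$. The conductor of a reduced plane curve of degree $n$ imposes independent conditions on the forms of degree $n$. So $T_p\B_1+\cc_p=T_p\B$, and the distributions of Proposition \ref{extension} can be restricted to $\B_1$.

The function $Z$ and the coefficients of $ZM_o$ are restrictions of elements of $\I$. We thus obtain local extensions whose wave front sets annihilate $\cc_p\cap T_p\B_1$. Near nodal curves, they are the integrable functions described above, and all relations on $\B_1$ persist for the same reason as on $\B$.

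Stratify the other curves semialgebraically into equisingular families. By Zariski's theorem \cite{Zariski}, an equisingular family of reduced, non-nodal plane curves has codimension greater than their $\delta$-invariant, which is the codimension of the conductor. So at each point of a stratum there is a function $x$, vanishing on the stratum, such that $\pm dx$ is not in the wave front sets.

Apply Lemma \ref{push} stratum by stratum, in order of increasing codimension. It shows that the local extensions agree and have the stated support, and that the errors in the identities vanish. Since $Z\geq0$, it also shows that $Z$ is locally integrable and equal to its extension.
\end{proof}

\section{Representation of the product}\label{product}

Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. Let $\mathcal H$ be the set of hyperbolic forms that are positive at the $e_i$ and have a cone containing all three. By the Helton--Vinnikov theorem \cite{HV}, these are the forms $\det(w_1G_1+w_2G_2+w_3G_3)$ with $G_i$ real, symmetric and positive definite. When $p(e_3)=1$, define $X,Y,H\in\overline{\a^+}$ by
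\begin{align}
p(w_1,w_2,0)&=e^{2\tr Y}\prod_i(w_2+e^{2x_i}w_1),\nonumber\\
p(0,w_2,w_3)&=\prod_i(w_3+e^{2y_i}w_2),\label{edges}\\
p(w_1,0,w_3)&=\prod_i(w_3+e^{2h_i}w_1).\nonumber
\end{align}
For given $X$ and $Y$, the possible $H$ form the set $\mathcal S(X,Y)$ of logarithms of the singular values of $e^YOe^X$, with $O$ orthogonal. This is the support of the product formula in the geometric case. On it we have $\tr H=\tr X+\tr Y$, and the Gelfand--Naimark inequalities give
\begin{align}
|H-X|\leq|Y|,\qquad|H-Y|\leq|X|.\label{Lid}
\end{align}

\begin{definition}
The equations (\ref{edges}) fix all the coefficients of $p$ except the $g$ coefficients of the monomials divisible by $w_1w_2w_3$. Let $\mathcal H(X,Y,H)\subset\R^g$ be the compact set of values of these coefficients for which $p\in\mathcal H$. With $dp$ the Lebesgue measure on $\R^g$, put
\[
K(X,Y,H)=d(H)\int_{\mathcal H(X,Y,H)}|\Delta(p)|^{m/2-1}\,|\Omega(p)|^{-r/2}\,\Theta(p)\,dp .
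\]
\end{definition}

Theorem \ref{distribution} will show that this kernel commutes with $L$. The next lemma shows that this is enough.

We use the following facts from \cite{HS,Opdam}. The spherical transform is a unitary map from $L^2(\a^+,d(X)^m\,dX)$ onto $L^2(\a^+,|{\bf c}(\lambda)|^{-2}d\lambda)$, with $d\lambda$ suitably normalized. It maps $C_c^\infty(\a)^W$ onto the invariant Paley--Wiener space, and it turns $L$ into multiplication by $-|\lambda|^2-|\rho|^2$. In particular, $C_c^\infty(\a)^W$ is a core for $L$.

\begin{lemma}\label{multiplier}
Let $\mathcal K$ be a bounded operator on $L^2(\a^+,d(X)^m\,dX)$ that commutes with $L$ and enlarges supports by at most a fixed distance. Then $\mathcal K$ is a multiplier for the spherical transform.
\end{lemma}

\begin{proof}
Let $\hat f\in C_c^\infty(\a^+)$, and let $U\subset\a^+$ be a compact neighbourhood of its support. Put $f_t=e^{itL}f$, with $t\to+\infty$. On $2tU$, the Harish-Chandra expansion shows that $d(X)^{m/2}\phi_\lambda(e^X)$ is a constant multiple of $\sum_{w\in W}{\bf c}(w\lambda)e^{i\langle w\lambda,X\rangle}$, up to an error that is exponentially small in $t$.

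Insert this in the inversion formula. The terms with $w\neq1$ have no stationary point and are negligible. The term $w=1$ is a free Schr\"odinger wave packet. By the Plancherel formula its norm is $\|f\|$, and its norm outside $2tU$ tends to $0$. Since $\|f_t\|=\|f\|$, the norm of $f_t$ outside $2tU$ also tends to $0$.

If $\hat f$ and $\hat f'$ have disjoint supports, then $f_t$ and $f'_t$ concentrate on sets whose distance tends to infinity. So $\langle\mathcal Kf,f'\rangle=\langle\mathcal Kf_t,f'_t\rangle\to0$. Thus $\mathcal K$ commutes with the projections onto boxes in the variable $\lambda$, and it is a multiplier.
\end{proof}

\begin{theorem}\label{main}
Let $m\in\{1/3,\,1/2,\,2/3,\,1,\,4/3,\,3/2\}$ and $n\geq3$. For all $X,Y\in\overline{\a^+}$, there is a probability measure $\mu_{X,Y}$, supported in $\mathcal S(X,Y)$, such that
\[
\phi^{(m)}_\lambda(e^X)\,\phi^{(m)}_\lambda(e^Y)=\int\phi^{(m)}_\lambda(e^H)\,d\mu_{X,Y}(H)\qquad\hbox{for all }\lambda\in\C^n.
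\]
For almost all $(X,Y)$, its support is exactly $\mathcal S(X,Y)$ and
\begin{align}
d\mu_{X,Y}(H)=\frac{K(X,Y,H)\,dH}{\int K(X,Y,H')\,dH'},\label{kernel}
\end{align}
where $dH$ is the Lebesgue measure on $\tr H=\tr X+\tr Y$.
\end{theorem}

\begin{proof}
We work on the open set of forms that are positive at the $e_i$ and for which $p(0,w_2,1)$ has $n$ distinct negative roots. Such forms are reduced. In this set, $\mathcal H$ is open and closed among the forms that are hyperbolic with respect to $e_1$. So we may apply Theorem \ref{distribution}, with $o=e_1$ and $\ell=w_1$, keeping only the part supported on $\mathcal H$.

Let $d\mu=p(e_1)^{-\varkappa}Z\,dp$, which is a positive Radon measure. Define a symmetric tensor $\Gamma$, with distribution coefficients, by
\[
\Gamma\big(dp(w),dp(w')\big)=p(e_1)^{-\varkappa}\,w_1w_1'\,ZM_{e_1}(w,w').
\]
It annihilates the differentials of the coefficients of $p(0,w_2,w_3)$. By (\ref{div}) and the second formula in (\ref{bez}),
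\[
\dv\big(\Gamma\,dp(w)\big)=\big(\varkappa\,w_1\partial_1p(w)-k\,w_1^2\partial_1^2p(w)\big)\,\mu .
\]
The operator on the right multiplies the terms of degree $j$ in $w_1$ by $j(1+k(n-j))$. This is the eigenvalue of $L/4$ on the $j$-th elementary symmetric function of $e^{2X}$.

By the first formula in (\ref{bez}), the restriction of $\Gamma$ to these symmetric functions is $\mu$ times the principal symbol of $L/4$. Every $f\in C^\infty(\a)^W$ is a smooth function of them. Therefore
\[
\dv\big(\Gamma\,d(f(X))\big)=\tfrac14(Lf)(X)\,\mu .
\]
The line $w_2=0$ also passes through $e_1$, so the same holds with $H$ in place of $X$.

Let $f\in C_c^\infty(\a)^W$ and $f'\in C^\infty(\a)^W$. Let $\beta$ be a test function of the coefficients of $p(0,w_2,w_3)$. Then $\beta f(X)$ has compact support on $\mathcal H$. Integrating by parts and using the symmetry of $\Gamma$, we get
\begin{align}
\int\beta\,(Lf)(X)\,f'(H)\,d\mu&=\int\beta\,f(X)\,(Lf')(H)\,d\mu,\label{sym}\\
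\int\beta\,\big(f\,Lf'+\langle\nabla f,\nabla f'\rangle\big)(X)\,d\mu&=0,\label{marg}
\end{align}
and (\ref{marg}) also holds with $H$ in place of $X$.

By Fubini's theorem and homogeneity, for almost every $Y$ these identities hold, without $\beta$, on the slice where $p(e_3)=1$ and $Y$ is fixed. Consider the image of the measure on this slice under $(X,H)$. Its two marginals are absolutely continuous. Taking $f'=x_i$ locally in (\ref{marg}) shows that they are multiples of $d(X)^m\,dX$ and $d(H)^m\,dH$. For general $Y$ they are not zero, by Lemma \ref{positive}.

For fixed $X$ and $Y$, the Jacobian of the coefficients of $p(w_1,0,w_3)$ with respect to $H$ is proportional to $d(H)$. So the conditional law of $H$ given $X$ is the measure (\ref{kernel}). Put $\mathcal Kf(X)=\int f\,d\mu_{X,Y}$. By the form of the marginals, $\mathcal K$ is bounded on $L^2$. It commutes with $L$ by (\ref{sym}), and it enlarges supports by at most $|Y|$ by (\ref{Lid}). By Lemma \ref{multiplier}, there is a function $b$ such that
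\[
\int\phi_\lambda(e^H)\,d\mu_{X,Y}(H)=b(\lambda)\,\phi_\lambda(e^X)
\]
for almost all $X$ and almost all real $\lambda$. Letting $X\to0$ and using (\ref{Lid}) again, we find $b(\lambda)=\phi_\lambda(e^Y)$.

Both sides of the product formula are entire in $\lambda$. It therefore holds for all $\lambda$ and almost all $(X,Y)$. Weak limits give it for all $(X,Y)$, with support in $\mathcal S(X,Y)$.

Finally, the forms in $\mathcal H$ with given $(X,Y)$ and $p(e_3)=1$ are the image of ${\bf SO}(n)$ under an analytic map. For general $(X,Y)$, the smooth ones are dense among them. They also form an open set in the space of the remaining coefficients, and $Z>0$ on it. So the support is all of $\mathcal S(X,Y)$.
\end{proof}

\begin{remark}
For $m=1$, only the formula (\ref{kernel}) is new. Other descriptions of the geometric kernels were given by Graczyk and Sawyer \cite{GS} and, in the flat case for $n=3$, by Coquereaux and Zuber \cite{CZ}. Relations such as Lemma \ref{null} are familiar in the conformal field theory of the series \cite{MMS,Deligne}. Our use of $F_2$ was suggested by the failure of surjectivity of the Gaussian map for certain curves on surfaces \cite{Wahl}. Lemma \ref{multiplier} is the asymptotic velocity argument of scattering theory.
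\end{remark}

\section{The Dunkl setting}\label{Dunkl}

Let $\psi^{(m)}_\lambda$ be the generalized spherical function in the Dunkl setting, that is, the multivariate Bessel function of type $A_{n-1}$. As R\"osler and Voit observed \cite{RV}, a positive product formula passes to the rational limit.

\begin{theorem}
Let $m$ be as in Theorem \ref{main}. For all $X,Y\in\overline{\a^+}$, there is a probability measure $\check\mu_{X,Y}$ such that
\[
\psi^{(m)}_\lambda(e^X)\,\psi^{(m)}_\lambda(e^Y)=\int\psi^{(m)}_\lambda(e^H)\,d\check\mu_{X,Y}(H)\qquad\hbox{for all }\lambda\in\C^n.
\]
It is supported in Horn's polytope, the set of spectra of the matrices $OXO^{-1}+Y$ with $O$ orthogonal.
\end{theorem}

\begin{proof}
By \cite[Theorem 4.13]{DeJeu}, $\phi^{(m)}_{\lambda/\epsilon}(e^{\epsilon X})$ tends to $\psi^{(m)}_\lambda(e^X)$ locally uniformly as $\epsilon\to0$. By (\ref{Lid}), the images of $\mu_{\epsilon X,\epsilon Y}$ under $H\mapsto H/\epsilon$ are probability measures on the ball of radius $|X|+|Y|$. Any weak limit point satisfies the formula. The statement on the support follows from
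\[
e^{\epsilon Y}Oe^{2\epsilon X}O^{-1}e^{\epsilon Y}=\exp\big(2\epsilon(OXO^{-1}+Y)+o(\epsilon)\big),
\]
which holds uniformly in $O$.
\end{proof}

In the language of \cite{GM}, the $\beta$-sum and the $\beta$-product of two arbitrary spectra of any size are thus probability distributions for $\beta=1/3$, $1/2$, $2/3$, $4/3$ and $3/2$.

\section{Conclusion}

The proof replaces the compact group of the geometric case by the space of hyperbolic curves, and Haar measure by the density $Z$. It depends on the cancellation in Proposition \ref{key}. That cancellation requires both the relation $m=(10-r)/6$ and the quartic identity for the roots, so the method gives isolated multiplicities only.

The two other members of the exceptional series, $G_2$ and $F_4$, have central charges $14/5$ and $26/5$ at level one. They should lead in the same way to $m=6/5$ and $m=4/5$, with non-abelian conformal blocks in place of $\Theta$; we have not carried this out. For general $m$, the conjecture remains open. Section \ref{product} shows that it would suffice to find a nonzero density $Z\geq0$, homogeneous of the degree given by (\ref{degree}), and a form $M_o$ with the properties stated in Theorem \ref{distribution}.

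\end{document}
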